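\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pilip}{\pi^{\mathrm{Lip}}}
\newcommand{\pist}{\pi^{\mathrm{st}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\haus}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}

\newtheorem{thm}{Theorem}
\newtheorem{question}{Question}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title{Lipschitz fillings of spheres in the Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  Let $\alpha$ be a Lipschitz embedding of $S^n$ in the Heisenberg
  group $\H^n$, $n\ge 2$, and let $\beta:S^k\to S^n$ be Lipschitz.
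  Wenger and Young showed that $\alpha\circ\beta$ has a Lipschitz
  filling if $n+2\le k<2n-1$.  We give a homotopy-theoretic condition
  on $\beta$ which, for every $k$ and every $n\ne 3$, is necessary and
  sufficient for a filling to exist.  When $n=3$ it is necessary, and
  it is sufficient for classes of odd order.  In particular, every
  homotopy group of $S^2$ injects into the corresponding Lipschitz
  homotopy group of $\H^2$.  We also determine, for all $k$ and
  $n\ge 2$, which maps $S^k\to S^n$ have Lipschitz fillings of rank at
  most $n$ in $\R^{n+1}$.  Finally, we show that $\pilip_k(\H^n)\ne 0$
  for all $k\ge 8n$, and for all $k\ge n$ if $n$ is $2$ or $3$.
\end{abstract}

\maketitle

Wenger and Young \cite{WY} discovered that an essential map
$S^k\to S^n$ can acquire a Lipschitz null-homotopy when $S^n$ is
embedded in the Heisenberg group $\H^n$.  Their result is part of the
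study of the Lipschitz homotopy groups $\pilip_k(\H^n)$, which
DeJarnette, Haj{\l}asz, Lukyanenko, and Tyson \cite{DHLT} defined by
requiring spheres and homotopies to be Lipschitz for the
Carnot--Carath\'eodory metric.

Few of these groups are understood.  They vanish if $k<n$
\cite{Gromov, WYext} and if $n=1$ and $k\ge 2$ \cite{WY}.  To our
knowledge, they have been shown to be nonzero in only three cases:
$k=n$ \cite{Gromov, BF}, $k=2n-1$ with $n$ even \cite{HST}, and
$k=n+1$ with $n\ge 2$ \cite{Haj}.  (See \cite{Kum} for an account of
these results and \cite{HMS} for H\"older analogues.)  In each case the
nontrivial class is a composition $\alpha\circ\beta$ of a map
$\beta:S^k\to S^n$ with a bilipschitz embedding $\alpha:S^n\to\H^n$.
This leads to two questions.

\begin{question}[{cf.\ \cite[4.17]{DHLT}}]\label{q:kernel}
  What is the kernel of $\alpha_*:\pi_k(S^n)\to\pilip_k(\H^n)$?
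\end{question}

\begin{question}[{conjectured in \cite{Haj}}]\label{q:haj}
  Does $\pi_k(S^n)\ne 0$ imply $\pilip_k(\H^n)\ne 0$?
\end{question}

The main theorem of \cite{WY} says that $\alpha_*=0$ when
$n+2\le k<2n-1$.  More generally, by \cite[Thm.~7]{WY}, $\beta$ lies in
the kernel if $k\ge n+2$ and
\begin{equation}\label{eq:distrib}
  (\iota_1+\iota_2)\circ\beta=\iota_1\circ\beta+\iota_2\circ\beta
  \quad\text{in }\pi_k(S^n\vee S^n),
\end{equation}
where $\iota_1$ and $\iota_2$ are the inclusions of the two summands.

In this paper we answer Question~\ref{q:kernel} for all $k$ and all
$n\ne 3$.  The answer comes from replacing the spheres in
\eqref{eq:distrib} by Postnikov sections.  Let $P_jS^n$ denote the
space obtained from $S^n$ by attaching cells of dimension at least
$j+2$ so as to kill all homotopy groups in degrees above $j$.

\begin{thm}\label{thm:heis}
  Let $n\ge 2$, let $P=P_{n+1}S^n$, and let $\beta:S^k\to S^n$ be
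  Lipschitz.  Each of the following conditions implies the next.
  \begin{itemize}
  \item[(a)] For every Lipschitz map $\alpha:S^n\to\H^n$, the map
    $\alpha\circ\beta$ has a Lipschitz extension $D^{k+1}\to\H^n$.
  \item[(b)] Such an extension exists for some injective Lipschitz map
    $\alpha$.
  \item[(c)] $(\iota_1+\iota_2)\circ\beta=0$ in $\pi_k(P\vee P)$.
  \end{itemize}
  If $n\ne 3$, or if $n=3$ and $\beta$ has odd order, the three
  conditions are equivalent.
\end{thm}

If $k\ge n+2$, then $\pi_k(P)=0$, so \eqref{eq:distrib} implies (c).
Wenger and Young also constructed fillings of low rank in Euclidean
space \cite[Thms.~2 and 8]{WY}; for $C^1$ versions, see \cite{GHP}.
For this problem our criterion has no exceptions.

\begin{thm}\label{thm:eucl}
  Let $n\ge 2$ and $P=P_nS^n=K(\Z,n)$.  A Lipschitz map
  $\beta:S^k\to S^n$ has a Lipschitz extension $D^{k+1}\to\R^{n+1}$
  with derivative of rank at most $n$ almost everywhere if and only if
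  $(\iota_1+\iota_2)\circ\beta=0$ in $\pi_k(P\vee P)$.
\end{thm}

In both theorems, the condition says that $\beta$ becomes
null-homotopic under the natural map $S^n\to\Sigma\Omega P$
(Lemma~\ref{lem:fold}).  When $n=2$, this forces $\beta$ to be trivial.

\begin{cor}\label{cor:two}
  If $\alpha:S^2\to\H^2$ is injective and Lipschitz, then
  $\alpha_*:\pi_k(S^2)\to\pilip_k(\H^2)$ is injective for every $k$.
  Every Lipschitz extension $D^{k+1}\to\R^3$ of an essential map
  $S^k\to S^2$ has rank $3$ on a set of positive measure.
\end{cor}
\begin{proof}
  Since $\Sigma\Omega K(\Z,2)\simeq S^2$, the condition in
  Theorem~\ref{thm:eucl} holds only if $\beta$ is null-homotopic.
  Composing with the map $P_3S^2\to K(\Z,2)$ shows that the same is
  true of condition (c).
\end{proof}

Thus finite groups such as $\pi_4(S^2)$ are rank-essential in the sense
of Haj{\l}asz, Schikorra, and Tyson, who asked whether any finite
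homotopy group of a sphere has this property \cite[\S1]{HST}.  For
larger $n$, on the other hand, we find many new fillings.  If
$k\le 3n-3$, the two sides of \eqref{eq:distrib} differ by
$[\iota_1,\iota_2]\circ h(\beta)$, where $h(\beta)\in\pi_k(S^{2n-1})$
is the Hopf invariant of $\beta$ \cite[Ch.~XI, \S8]{Wh}.

\begin{cor}\label{cor:meta}
  Let $k\le 3n-3$ and let $\beta:S^k\to S^n$ be Lipschitz.
  \begin{enumerate}
  \item Suppose that $n\ge 4$, $k\ge n+2$, and $\alpha:S^n\to\H^n$ is
    injective and Lipschitz.  Then $\alpha\circ\beta$ is nontrivial in
    $\pilip_k(\H^n)$ if and only if $k\in\{2n-1,2n\}$ and
    $h(\beta)\ne0$.
  \item Suppose that $n\ge 2$ and $k\ge n+1$.  Then $\beta$ fails to
    have an extension as in Theorem~\ref{thm:eucl} if and only if
    $k=2n-1$ and $h(\beta)\ne 0$.
  \end{enumerate}
\end{cor}

For example, let $n\ge 6$ be even, let $\gamma\in\pi_{2n+2}(S^{2n-1})$
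have order $3$, and let $\beta=[\id,\id]\circ\gamma$.  Then
$h(\beta)=\pm2\gamma\ne0$, so \eqref{eq:distrib} fails, yet
$\alpha\circ\beta$ has a Lipschitz filling.

Our obstruction also applies to spheres that do not factor through
$S^n$.  We use our fillings as building blocks for such spheres and
obtain the following.

\begin{thm}\label{thm:nonzero}
  Let $k\ge n\ge 2$.  Then $\pilip_k(\H^n)\ne 0$ if $k\equiv 1$ or $2$
  modulo $n-1$, if $k=2n+2$, or if $k\ge 8n$.
\end{thm}

In particular, for $n=2,3$ the group $\pilip_k(\H^n)$ is nonzero
exactly when $k\ge n$.  So Question~\ref{q:haj} has a positive answer
for these $n$, and for each larger $n$ it has a positive answer for all
but finitely many $k$.

Our fillings come from the self-similar construction of \cite{WY},
which goes back to Kaufman \cite{Kau}.  We use that construction to
invert an operator on Lipschitz homotopy groups, and then apply
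obstruction theory in a space of homotopy fixed points.  Our
obstruction starts from Haj{\l}asz's use of dimension theory in
\cite{Haj}.  We apply his argument to a skeleton of the domain and
observe that it can be localized in the target.  Steenrod operations,
which enter the proof of Theorem~\ref{thm:nonzero}, were used in a
different way by Guth \cite{Guth} to obstruct maps of small dilation.

Two problems are left open.  We do not know whether (c) implies (a) for
classes of even order in $\pi_k(S^3)$.  We also do not settle the
question in \cite{WY} of whether the whole group $\pilip_k(\H^n)$
vanishes for $n+2\le k<2n-1$; the groups in which our invariants lie
are zero in that range.

\section{Preliminaries}

This section lists the facts we need about $\H^n$, translates Lipschitz
extension problems into homotopy theory, and records two lemmas on
wedges.  From now on, $n\ge 2$ and $I=[0,1]$.  We identify round balls
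with cubes by bilipschitz homeomorphisms of the ambient Euclidean
spaces, so that $S^n=\partial I^{n+1}$.  This does not affect bounds on
rank.

\subsection{Heisenberg groups}
We view $\H^n$ as $\R^{2n}\times\R$ with its left-invariant
Carnot--Carath\'eodory metric.  This metric is complete, and it is
multiplied by $r$ under the dilation $\delta_r(v,z)=(rv,r^2z)$.  On
each bounded set, $\dist(p,q)$ is at most a constant times
$|p-q|^{1/2}$.  There is a bilipschitz embedding $S^n\to\H^n$
\cite{BF, DHLT}.  We use three further results.
\begin{itemize}
\item[(H1)] There is a constant $\Lambda_0=\Lambda_0(n)$ such that for
  $1\le j\le n$, every $L$-Lipschitz map $\partial I^j\to\H^n$ has a
  $\Lambda_0L$-Lipschitz extension to $I^j$ \cite[3.5.D]{Gromov},
  \cite{WYext}.
\item[(H2)] If $j>n$, every Lipschitz image in $\H^n$ of a subset of
  $\R^j$ has $\haus^j$-measure zero \cite{AK, Mag}.
\item[(H3)] A compact set $E\subset\H^n$ with $\haus^{n+2}(E)=0$ has
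  topological dimension at most $n$.  This is \cite[3.1.A]{Gromov}, in
  the form stated in \cite[\S2]{Haj}.
\end{itemize}

\subsection{Admissible maps}
We treat two cases together.  In the \emph{Heisenberg case},
$$X=\H^n,\qquad d=n+2,$$
and a map from a compact polyhedron to $X$, or to any other metric
space, is \emph{admissible} if it is Lipschitz.  In the \emph{Euclidean
case},
$$X=\R^{n+1},\qquad d=n+1,$$
and a map from a compact polyhedron to $X$ is \emph{admissible} if it
is Lipschitz and its derivative has rank at most $n$ almost everywhere
on each maximal simplex of some triangulation.

\begin{lemma}\label{lem:compose}
  If $f:Q\to X$ is admissible and $g:Q'\to Q$ is a Lipschitz map of
  compact polyhedra, then $f\circ g$ is admissible.
\end{lemma}
\begin{proof}
  Only the Euclidean case needs an argument.  Two Lipschitz maps have
  the same derivative almost everywhere on the set where they agree, so
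  we may assume that $Q$ is a simplex and that $g$ is a Lipschitz map
  $\R^p\to Q$.  By Fubini's theorem, for each $t\in(0,1)$ there is a
  $v_t\in Q$ such that $g_t=(1-t)g+tv_t$ sends almost every point to a
  point where $f$ is differentiable with rank at most $n$.  The
  $(n+1)$-minors of $D(f\circ g_t)$ then vanish almost everywhere.  As
  $t\to0$, the maps $f\circ g_t$ converge uniformly to $f\circ g$ with
  bounded Lipschitz constants, so these minors converge weakly to those
  of $D(f\circ g)$.
\end{proof}

For a target $Y$ as above, let $L(Y)$ be the simplicial set whose
$j$-simplices are the admissible maps $\Delta^j\to Y$, and let $M(Y)$
be its geometric realization.  A map on a compact polyhedron is
Lipschitz if it is Lipschitz on each closed simplex.  Hence, once a
polyhedron $Q$ is triangulated and its vertices are ordered, admissible
maps $Q\to Y$ are the same as simplicial maps $Q\to L(Y)$.  Since each
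horn is a Lipschitz retract of its simplex, $L(Y)$ is a Kan complex.

We use the same letter for an admissible map $Q\to Y$ and for its
realization $Q\to M(Y)$.  Ordered triangulations of the two ends of
$Q\times I$ extend to $Q\times I$, so the homotopy class of the
realization depends only on the admissible homotopy class of the map.
Realization commutes up to homotopy with precomposition by Lipschitz
maps of polyhedra, because these are Lipschitz homotopic to simplicial
maps.  The standard properties of Kan complexes \cite{May} now give the
following principle.
\begin{itemize}
\item[$(*)$] An admissible map $Q_0\to Y$ on a subpolyhedron
  $Q_0\subset Q$ has an admissible extension to $Q$ if and only if the
  map $Q_0\to M(Y)$ has a continuous extension to $Q$.
\end{itemize}
Likewise, every homotopy class of maps $Q\to M(Y)$ is represented by an
admissible map, and $\pi_k(M(\H^n))=\pilip_k(\H^n)$.

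\subsection{Postnikov sections and wedges}
In both cases, we set
$$P=P_{d-1}S^n\qquad\text{and}\qquad Z=P_{d-2}S^{n-1}.$$
Thus $P$ is the space in Theorem~\ref{thm:heis} or
Theorem~\ref{thm:eucl}, and $\pi_j(P)=0$ for $j\ge d$.  The complex $Z$
is obtained from $S^{n-1}$ by attaching cells of dimension at least
$d$, and $\pi_j(Z)=0$ for $j\ge d-1$.  The adjoint of the inclusion
$S^n\to P$ extends to a map
$$\zeta:Z\to\Omega P.$$
In the Euclidean case $\zeta$ is a homotopy equivalence.  In the
Heisenberg case it is a homotopy equivalence for $n\ge4$, since the
suspension $\pi_n(S^{n-1})\to\pi_{n+1}(S^n)$ is then an isomorphism.

\begin{lemma}\label{lem:fold}
  A class $\beta\in\pi_k(S^n)$ satisfies
  $(\iota_1+\iota_2)\circ\beta=0$ in $\pi_k(P\vee P)$ if and only if
  its image in $\pi_k(\Sigma\Omega P)$ is zero.
\end{lemma}
\begin{proof}
  The pullback of the path fibration along the fold map
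  $\nabla:P\vee P\to P$ consists of two contractible spaces glued along
  $\Omega P$.  So the homotopy fiber of $\nabla$ is $\Sigma\Omega P$.
  Since $\nabla$ has a section, $\pi_j(\Sigma\Omega P)$ maps
  isomorphically onto the kernel of $\nabla_*$ for every $j$.  In
  particular, the generator $S^n\to\Sigma\Omega P$ of
  $\pi_n(\Sigma\Omega P)$ maps to $\pm(\iota_1-\iota_2)$.  A reflection
  of $S^n$ extends to a self-equivalence of $P$, and applying this to
  one summand turns $\pm(\iota_1-\iota_2)$ into $\iota_1+\iota_2$.
\end{proof}

If $B_1$ and $B_2$ are simply connected, the homotopy fiber of
$B_1\vee B_2\to B_1\times B_2$ is naturally equivalent to
$\Sigma(\Omega B_1\wedge\Omega B_2)$ \cite{Ganea}.  Let $w$ be its
inclusion into $B_1\vee B_2$.  The fibration splits after looping, so
$\Omega w$ has a left homotopy inverse.  For a based map
$f:Y\to\Omega B$, with $B$ simply connected, define the iterated
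Whitehead products
$$w_q(f):\Sigma Y^{\wedge q}\to\textstyle\bigvee_qB
\qquad\text{by}\qquad
w_1(f)^\flat=f,\quad w_q(f)=w\circ\Sigma(w_{q-1}(f)^\flat\wedge f),$$
where $\flat$ denotes the adjoint.  Up to homotopy, they are natural in
$Y$ and $B$.  When $Y$ is a sphere, $w_2(f)$ is the usual Whitehead
product up to sign.

\begin{lemma}\label{lem:whitehead}
  For $q\ge2$, the map
  $w_q=w_q(\id):\Sigma(\Omega P)^{\wedge q}\to\bigvee_qP$ is injective
  on homotopy groups.
\end{lemma}
\begin{proof}
  Suppose that $\Sigma w_{q-1}^\flat$ has a left homotopy inverse, as
  it does for $q=2$.  Then so does $\Sigma(w_{q-1}^\flat\wedge\id)$,
  and hence so does $\Omega w_q$.  This gives the injectivity.  The map
  $w_q^\flat$ is the composition of $\Omega w_q$ with a map of the form
  $Y\to\Omega\Sigma Y$, whose suspension has the evaluation map as a
  left inverse.  So $\Sigma w_q^\flat$ has a left homotopy inverse, and
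  the induction continues.
\end{proof}

\section{Constructing extensions}\label{sec:construct}

Here we prove the sufficiency statements in Theorems~\ref{thm:heis} and
\ref{thm:eucl}.  The main step is the following extension result.

\begin{prop}\label{prop:extend}
  Let $\alpha:S^n\to X$ be any Lipschitz map in the Heisenberg case and
  the inclusion in the Euclidean case.  Then $\alpha:S^n\to M(X)$
  extends to a continuous map $\Sigma Z\to M(X)$.
\end{prop}

In the Euclidean case, $S^n$ is a sum of small copies of itself.  In
the Heisenberg case, Wenger and Young decompose a sphere into small
spheres, but these need not be copies of the original.  We recover
exact self-similarity by considering all spheres at once.

\begin{lemma}\label{lem:model}
  There are a complete metric space $\cX$, an admissible map
  $A:S^n\to\cX$, a number $\lambda>0$, and $\lambda$-Lipschitz maps
  $\sigma_1,\dots,\sigma_N:\cX\to\cX$ with the following properties.
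  \begin{enumerate}
  \item In the Euclidean case, $\cX=\R^{n+1}$, $A$ is the inclusion,
    and the $\sigma_i$ are homotheties.  In the Heisenberg case, every
    Lipschitz map $S^n\to\H^n$ equals $\varphi\circ A$ for some
    Lipschitz map $\varphi:\cX\to\H^n$.
  \item The space $M(\cX)$ is simply connected, and
    $[A]=\sum_i[\sigma_i\circ A]$ in $\pi_n(M(\cX))$.
  \item For each $\ell\ge d+1$, the interior of $I^\ell$ contains $N$
    disjoint closed axis-parallel cubes of side $\lambda$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Let $1/\epsilon$ be a large integer.  Suppose that an $(n+1)$-ball
  with boundary $S^n$ is tiled by $N$ cubes of side $\epsilon$.  Let
  $J$ be the $n$-skeleton of the tiling, with its path metric, and let
  $\theta_i:S^n\to J$ be an orientation-preserving similarity onto the
  boundary of the $i$th cube.  Since $J$ is $(n-1)$-connected, the
  Hurewicz theorem gives
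  \begin{equation}\label{eq:tiling}
    [S^n]=\sum_i[\theta_i]\quad\text{in }\pi_n(J).
  \end{equation}

  In the Euclidean case, we tile $I^{n+1}$ by $N=\epsilon^{-d}$ cubes,
  put $\lambda=\epsilon$, and let $\sigma_i$ be the homothety of ratio
  $\epsilon$ taking $I^{n+1}$ to the $i$th cube.  All Lipschitz maps on
  polyhedra of dimension at most $n$ are admissible.  So $M(\cX)$ is
  simply connected, and (2) follows from \eqref{eq:tiling}.

  In the Heisenberg case, we follow the proof of \cite[Thm.~7]{WY} and
  tile the ball
  $$(S^n\times[0,1/\epsilon])\cup(I^{n+1}\times\{0\})$$
  by $N\le(2n+3)\epsilon^{-d}$ cubes.  Let $\cA$ be the set of
  $1$-Lipschitz maps $S^n\to\H^n$ that take a fixed base point to the
  identity.  For $a\in\cA$, define $\bar a:J\to\H^n$ as follows.  On
  the boundary $S^n\times\{1/\epsilon\}$, let $\bar a=a$.  Send each
  vertex $(v,t)$ with $t>0$ to $\delta_{\epsilon t}(a(v))$ and each
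  vertex with $t=0$ to the identity.  Adjacent vertices with the same
  $t$ have images at distance at most $\epsilon$.  Adjacent vertices
  with the same $v$ have images in a fixed bounded set at Euclidean
  distance $O(\epsilon^2)$, hence at distance $O(\epsilon)$ in $\H^n$.
  Applying (H1) to the remaining cells in order of dimension, we obtain
  a $\Lambda$-Lipschitz map $\bar a$, where $\Lambda$ depends only on
  $n$.  With $\lambda=\Lambda\epsilon$, we can write
  $$\bar a\circ\theta_i=g_{a,i}\circ a_i,$$
  where $a_i\in\cA$ and $g_{a,i}$ is $\delta_\lambda$ followed by a
  left translation.  The translating elements are bounded independently
  of $a$.

  Let $\cX$ be the space of bounded functions $\cA\to\H^n$ with the
  supremum metric.  It is complete.  Define $\bar A:J\to\cX$ and
  $\sigma_i:\cX\to\cX$ by
  $$\bar A(y)(a)=\bar a(y),\qquad\sigma_i(x)(a)=g_{a,i}(x(a_i)),$$
  and let $A=\bar A|_{S^n}$.  Then $\bar A$ is Lipschitz, $\sigma_i$ is
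  $\lambda$-Lipschitz, and $\bar A\circ\theta_i=\sigma_i\circ A$.  So
  \eqref{eq:tiling} gives the relation in (2).  Using (H1) for $j=1,2$
  in each coordinate shows that $M(\cX)$ is simply connected.  Every
  Lipschitz map $S^n\to\H^n$ is obtained from some $a\in\cA$ by a
  dilation and a translation, and evaluation at $a$ is $1$-Lipschitz on
  $\cX$.  This proves (1).

  In both cases $N=O(\epsilon^{-d})$ and $\lambda=O(\epsilon)$, so
  $N\le\lfloor1/(2\lambda)\rfloor^{d+1}$ if $\epsilon$ is small enough.
  This implies (3).
\end{proof}

For the rest of this section, let $M=M(\cX)$.  Since $M$ is simply
connected, we can ignore base points in its homotopy groups.  Each
$\sigma_i$ induces a self-map of $M$, and we set
$\tau=\sum_i(\sigma_i)_*$.  The first half of the next lemma is the
argument of \cite{WY} in our notation.

\begin{lemma}\label{lem:invert}
  The endomorphism $1-\tau$ of $\pi_j(M)$ is injective if $j\ge d$ and
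  surjective if $j\ge d+1$.
\end{lemma}
\begin{proof}
  Let $\ell\ge d+1$, let $K_1,\dots,K_N\subset I^\ell$ be cubes as in
  Lemma~\ref{lem:model}(3), and let $\kappa_i:I^\ell\to K_i$ be the
  homotheties of ratio $\lambda$.  Let $K$ be the complement in
  $I^\ell$ of the interiors of the $K_i$.  Suppose that $f:K\to\cX$ is
  admissible and that
  \begin{equation}\label{eq:boundary}
    f\circ\kappa_i=\sigma_i\circ f\quad\text{on }\partial I^\ell,
    \qquad i=1,\dots,N.
  \end{equation}
  We claim that $f$ has an admissible extension $F:I^\ell\to\cX$ with
  $F\circ\kappa_i=\sigma_i\circ F$ for all $i$.

  For a word $u$ in the letters $1,\dots,N$, let $\kappa_u$ and
  $\sigma_u$ be the corresponding compositions, and put
  $F=\sigma_u\circ f\circ\kappa_u^{-1}$ on $\kappa_u(K)$.  These maps
  are $\Lip(f)$-Lipschitz, and by \eqref{eq:boundary} they agree on
  overlaps.  The union of the sets $\kappa_u(K)$ with $|u|<r$ is the
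  complement of the interiors of $N^r$ disjoint cubes.  Two points of
  this union can be joined within it by following the segment between
  them and going around the boundary of each cube that the segment
  enters.  This multiplies the length by at most a constant depending
  on $\ell$.  Hence $F$ is Lipschitz on $\bigcup_u\kappa_u(K)$.  Since
  $N\lambda^\ell<1$, this set has full measure in $I^\ell$.  As $\cX$
  is complete, $F$ extends to a Lipschitz map on $I^\ell$, and in the
  Euclidean case it has rank at most $n$ almost everywhere.  The claim
  follows.

  Now let $f:\partial I^\ell\to\cX$ represent a class in
  $\pi_{\ell-1}(M)$ with $[f]=\tau[f]$, and define $f$ on each
  $\partial K_i$ by \eqref{eq:boundary}.  The only obstruction to
  extending $f:\partial K\to M$ over $K$ is
  $[f]-\sum_i[\sigma_i\circ f]=0$.  By $(*)$, $f$ has an admissible
  extension to $K$, and by the claim, to $I^\ell$.  Thus $[f]=0$, and
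  $1-\tau$ is injective on $\pi_{\ell-1}(M)$.

  Finally, let $y\in\pi_\ell(M)$ and fix $x_0\in\cX$.  Represent $y$ by
  an admissible map $f:I^\ell\to\cX$ that equals $x_0$ outside a small
  cube in the interior of $K$.  Using Lipschitz paths from $x_0$ to
  $\sigma_i(x_0)$, we can homotope $f$ near each $K_i$ so that
  $f=\sigma_i(x_0)$ on $K_i$.  Then $f|_K$ satisfies
  \eqref{eq:boundary}.  The resulting map $F$ is constant on
  $\partial I^\ell$, and it is obtained from $f$ by inserting a copy of
  $\sigma_i\circ F$ in each $K_i$.  Hence $[F]=y+\tau[F]$, and $1-\tau$
  is surjective on $\pi_\ell(M)$.
\end{proof}

\begin{proof}[Proof of Prop.\ \ref{prop:extend}]
  By Lemma~\ref{lem:model}(1), it is enough to extend $A:S^n\to M$ over
  $\Sigma Z$.  Choose the base point of $M$ so that $A$ is based, and
  let $s_i:M\to M$ be a based map homotopic to $\sigma_i$.  Define
  $T:\Omega M\to\Omega M$ by
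  $$T(\omega)=\omega^{-1}\cdot s_1\omega\cdots s_N\omega,$$
  and let $\Phi$ be its homotopy fiber over the constant loop.  On
  $\pi_j(\Omega M)=\pi_{j+1}(M)$, the map $T$ induces $\tau-1$.  We
  therefore have exact sequences
  $$\pi_{j+2}(M)\xrightarrow{\tau-1}\pi_{j+2}(M)\to\pi_j(\Phi)\to
  \pi_{j+1}(M)\xrightarrow{\tau-1}\pi_{j+1}(M),$$
  and Lemma~\ref{lem:invert} shows that $\pi_j(\Phi)=0$ for $j\ge d-1$.

  Since $\tau[A]=[A]$, the adjoint $A^\flat:S^{n-1}\to\Omega M$ lifts
  to a based map $S^{n-1}\to\Phi$.  The remaining cells of $Z$ have
  dimension at least $d$, so the lift extends over $Z$.  The adjoint of
  the composition $Z\to\Phi\to\Omega M$ is the required extension.
\end{proof}

\begin{proof}[Proof of sufficiency in Thms.\ \ref{thm:heis} and
  \ref{thm:eucl}]
  Suppose that $(\iota_1+\iota_2)\circ\beta=0$ in $\pi_k(P\vee P)$.  By
  Lemma~\ref{lem:fold}, $\beta$ is null-homotopic in $\Sigma\Omega P$.
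  In the Euclidean case, and in the Heisenberg case with $n\ge4$, we
  have $\Sigma\Omega P\simeq\Sigma Z$.  Proposition~\ref{prop:extend}
  then shows that $\alpha\circ\beta$ is null-homotopic in $M(X)$, and
  $(*)$ provides an admissible extension to $D^{k+1}$.  In the
  Heisenberg case with $n=2$, the map $\beta$ is null-homotopic in
  $\Sigma\Omega K(\Z,2)\simeq S^2$, so there is nothing to prove.

  It remains to treat the Heisenberg case with $n=3$ and $\beta$ of odd
  order.  Let $M'$ be the localization of $M$ away from $2$, so that
  $\pi_j(M')=\pi_j(M)\otimes\Z[\frac12]$.  As $A\circ\beta$ has odd
  order, it suffices to extend $A:S^3\to M'$ over $\Sigma\Omega P$.
  The $s_i$ induce self-maps of $M'$, and we replace $T$ by
  $$T':\Omega M'\to\Omega M',\qquad T'(\omega)=\omega^{-1}\cdot
  s_1\omega\cdots s_N\omega\cdot s_N\omega\cdots s_1\omega\cdot\omega^{-1}.$$
  This induces $2(\tau-1)$, so as before its fiber $\Phi'$ has
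  $\pi_j(\Phi')=0$ for $j\ge4$.  Let $R=S^2\cup e^4$ be the
  $4$-skeleton of $\Omega S^3$.  The map $R\to\Omega P$ is
  $4$-connected, so up to homotopy $\Omega P$ is obtained from $R$ by
  attaching cells of dimension at least $5$.  We therefore only need to
  lift $\Omega A|_R$ to $\Phi'$, that is, to show that
  $T'\circ\Omega A$ is null-homotopic on $R$.

  Let $p=\iota_1+\dots+\iota_N:S^3\to\bigvee_NS^3$, and let
  $A':\bigvee_NS^3\to M'$ be $s_i\circ A$ on the $i$th summand.  Then
  $A\simeq A'\circ p$, so $T'\circ\Omega A\simeq\Omega A'\circ g$,
  where
  $$g(\omega)=(p\omega)^{-1}\cdot\iota_1\omega\cdots\iota_N\omega\cdot
  \iota_N\omega\cdots\iota_1\omega\cdot(p\omega)^{-1}.$$
  The rational homology of $\Omega S^3$ is $\Q[x]$, and that of
  $\Omega\bigvee_NS^3$ is the tensor algebra on $x_1,\dots,x_N$, with
  all generators primitive of degree $2$.  The formal series $e^x$ is
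  group-like, so with $y=\sum_ix_i$,
  $$g_*(e^x)=e^{-y}e^{x_1}\cdots e^{x_N}e^{x_N}\cdots e^{x_1}e^{-y}.$$
  The linear and quadratic terms of this series vanish, so $g_*$ is
  zero on rational $H_2$ and $H_4$.  It follows that $g|_R$ factors up
  to homotopy through $R/S^2=S^4$, by a class in
  $\pi_4(\Omega\bigvee_NS^3)$ with zero rational Hurewicz image.  This
  group is the sum of $(\Z/2)^N$ and the free abelian group on the
  adjoints of the products $[\iota_i,\iota_j]$, $i<j$, whose Hurewicz
  images $\pm(x_ix_j-x_jx_i)$ are independent.  So the class has order
  at most $2$, and it vanishes in $\pi_4(\Omega M')$.
\end{proof}

\section{Obstructing extensions}\label{sec:obstruct}

We now finish the proofs of Theorems~\ref{thm:heis} and \ref{thm:eucl}
and deduce Corollary~\ref{cor:meta}.  An admissible map sends the
$d$-skeleton of its domain to a set of dimension at most $n$, and this
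lets us extend maps into $S^n$ over that skeleton.  The important point
is that the extension can be kept constant away from the preimage of a
prescribed open set in $X$.  By the \emph{support} of a map to a based
space, we mean the closure of the set where it differs from the base
point $*$.

\begin{lemma}\label{lem:support}
  Let $F:W\to X$ be an admissible map on a compact polyhedron, and let
  $S\subset W$ be an $n$-dimensional subpolyhedron on which $F$ is
  injective.  Let $V\subset X$ be open.  Then every continuous map
  $c:S\to S^n$ with support in $F^{-1}(V)$ extends to a continuous map
  $x:W\to P$ with support in $F^{-1}(V)$.
\end{lemma}
\begin{proof}
  Choose an open set $U\supset F(\supp c)$ with $\overline U\subset V$.
  Triangulate $W$, with $S$ as a subcomplex, so finely that every
  closed simplex whose image meets $U$ is mapped into $V$.  Let $W_0$
  be the subcomplex of simplices whose images miss $U$.

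  The compact set $E=F(W^{(d)})$ has $\haus^d(E)=0$, by (H2) in the
  Heisenberg case and by Lemma~\ref{lem:compose} and the area formula
  in the Euclidean case.  Hence $E$ has topological dimension at most
  $n$.  This follows from (H3) in the first case, and in the second
  from the fact that $E\subset\R^{n+1}$ has empty interior
  \cite[Thm.~IV.3]{HW}.  Consequently, every continuous map from a
  closed subset of $E$ to $S^n$ extends to $E$ \cite[Thm.~VI.4]{HW}.
  So there is a map $r:E\to S^n$ that equals $c\circ(F|_S)^{-1}$ on
  $F(S)$ and $*$ on $E\setminus U$.

  Put $x=r\circ F$ on $W^{(d)}$ and $x=*$ on $W_0$.  These definitions
  agree on the overlap and extend $c$.  The remaining simplices have
  dimension greater than $d$, and $\pi_j(P)=0$ for $j\ge d$, so $x$
  extends to a map $W\to P$.  Its support lies in the union of the
  closed simplices not in $W_0$, hence in $F^{-1}(V)$.
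\end{proof}

Maps $x_1,\dots,x_q:W\to P$ with disjoint supports are the coordinates
of a single map $W\to\bigvee_qP\subset P^q$.  This is the source of all
our invariants.

\begin{proof}[Proof of necessity in Thms.\ \ref{thm:heis} and
  \ref{thm:eucl}]
  Condition (a) implies (b) because $S^n$ has a bilipschitz embedding
  in $\H^n$.  In either case, suppose that $\alpha:S^n\to X$ is
  injective and Lipschitz and that $\alpha\circ\beta$ has an admissible
  extension to $D^{k+1}$.  Let $W\supset S^n$ be a compact polyhedron
  that is homotopy equivalent, relative to $S^n$, to the mapping cone
  of $\beta$.  By $(*)$, $\alpha$ has an admissible extension
  $F:W\to X$.

  Let $c_1,c_2:S^n\to S^n$ be maps of degree one supported in disjoint
  closed discs, so that $(c_1,c_2):S^n\to S^n\vee S^n$ represents
  $\iota_1+\iota_2$.  The images of the discs under $\alpha$ have
  disjoint open neighborhoods $V_1$ and $V_2$.  Applying
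  Lemma~\ref{lem:support} to each pair $c_i$, $V_i$, we extend
  $(c_1,c_2)$ to a map $W\to P\vee P$.  Since $\beta$ is null-homotopic
  in $W$, we conclude that $(\iota_1+\iota_2)\circ\beta=0$ in
  $\pi_k(P\vee P)$.
\end{proof}

\begin{proof}[Proof of Cor.\ \ref{cor:meta}]
  In both parts, $Z\simeq\Omega P$ and $k\ge d$.  Since $\pi_k(P)=0$,
  $$(\iota_1+\iota_2)\circ\beta=[\iota_1,\iota_2]\circ h(\beta)
  =w_2\circ b\circ h(\beta)\quad\text{in }\pi_k(P\vee P),$$
  where $b:S^{2n-1}\to\Sigma(Z\wedge Z)$ is the suitably oriented
  bottom cell.  By Lemma~\ref{lem:whitehead}, this class is zero if and
  only if $b\circ h(\beta)=0$.

  The other cells of $\Sigma(Z\wedge Z)$ have dimension at least $n+d$,
  so $b$ is injective on $\pi_k$ for $k\le n+d-2$.  Suppose instead
  that $k\ge n+d-1$.  Since $k\le3n-3$, the Freudenthal theorem shows
  that $h(\beta)$ is the $n$-fold suspension of a class in
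  $\pi_{k-n}(S^{n-1})$.  This class vanishes in $Z$ because
  $k-n\ge d-1$.  As $b$ factors through $\Sigma^nZ$, we get
  $b\circ h(\beta)=0$.  Thus the filling fails to exist exactly when
  $h(\beta)\ne0$ and $2n-1\le k\le n+d-2$.
\end{proof}

\section{Finding nontrivial classes}\label{sec:nontrivial}

This section proves Theorem~\ref{thm:nonzero}, so we work in the
Heisenberg case.  We place several copies of a finite part of
$\Sigma Z$ far apart in $\H^n$ and detect Whitehead products among them
with Lemma~\ref{lem:support}.

\begin{lemma}\label{lem:detect}
  If $\zeta$ induces a nonzero homomorphism
  $\pi_k(\Sigma Z^{\wedge q})\to\pi_k(\Sigma(\Omega P)^{\wedge q})$ for
  some $q\ge2$, then $\pilip_k(\H^n)\ne0$.
\end{lemma}
\begin{proof}
  Let $e:\Sigma Z\to P$ be the adjoint of $\zeta$, and let
  $\mu:Z\to\Omega\Sigma Z$ be the adjoint of the identity.  By
  naturality,
  $(\bigvee_qe)\circ w_q(\mu)\simeq w_q\circ\Sigma\zeta^{\wedge q}$.
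  Lemma~\ref{lem:whitehead} therefore gives a class
  $\gamma\in\pi_k(\bigvee_q\Sigma Z)$ with nonzero image in
  $\pi_k(\bigvee_qP)$.  We may regard $\gamma$ as a class in
  $\pi_k(\bigvee_q\Sigma Z')$ for a finite subcomplex
  $Z'\supset S^{n-1}$ of $Z$.

  Let $Y\supset S^n$ be a compact polyhedron homotopy equivalent to
  $\Sigma Z'$ relative to $S^n$.  By Proposition~\ref{prop:extend} and
  $(*)$, a bilipschitz embedding of $S^n$ extends to a Lipschitz map
  $G_0:Y\to\H^n$.  Form $B\simeq\bigvee_q\Sigma Z'$ by taking disjoint
  copies $Y_1,\dots,Y_q$ of $Y$ and joining their base points to a new
  vertex by arcs.  Define $G:B\to\H^n$ on the $Y_i$ by left translates
  of $G_0$ with disjoint images, and on the arcs by Lipschitz paths.
  We claim that $G\circ\gamma\ne0$ in $\pilip_k(\H^n)$.

  If not, then by $(*)$, $G$ has a Lipschitz extension to a compact
  polyhedron $W\supset B$ in which $\gamma$ is null-homotopic.  Let $S$
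  be the union of the spheres $S^n_i\subset Y_i$, and let $V_i$ be
  disjoint open neighborhoods of the sets $G(Y_i)$.  Let
  $c_i:S\to S^n$ be the identity on $S^n_i$ and $*$ on the other
  spheres.  Lemma~\ref{lem:support} gives a map $x:W\to\bigvee_qP$ that
  takes $Y_i$ into the $i$th summand and restricts to the inclusion on
  $S^n_i$.  The cells of $\Sigma Z'$ outside $S^n$ have dimension
  greater than $d$, so any two maps $\Sigma Z'\to P$ that agree on
  $S^n$ are homotopic relative to $S^n$.  As $\bigvee_qP$ is simply
  connected, $x|_B$ is homotopic to $\bigvee_qe$.  Hence
  $x\circ\gamma\ne0$, although $\gamma$ is null-homotopic in $W$.  This
  contradiction proves the claim.
\end{proof}

Put $m=n-1$, so that $Z=P_{m+1}S^m$, and write $\eta$ for the
suspensions of the Hopf map.  For a prime $p$, call an integer $s$
\emph{$p$-good} if some stable class in $\pist_{2m+s}(Z\wedge Z)$ has
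nonzero image in $H_{2m+s}(Z\wedge Z;\F_p)$.  The simplest such classes
arise because an element on the bottom cell of $Z\wedge Z$ can be
contracted in either factor, and the two contractions together form a
sphere.

\begin{lemma}\label{lem:good}
  Let $m\ge3$.  Then $3$ is $2$-good, and so is every positive multiple
  of $4$ that is at most $m$.  If $m=3$, then $4$ is $3$-good.
\end{lemma}
\begin{proof}
  In each case we choose a complex $C$ with bottom cell $S^m$ and a
  single top cell of dimension $m+s$:
  \begin{enumerate}
  \item for $s=3$ and $p=2$, let $C=S^m\cup_{\eta^2}e^{m+3}$;
  \item for $s=4i\le m$ and $p=2$, let $C$ be the $(m-4i)$-fold
    suspension of the $i$th smash power of the quaternionic projective
    plane;
  \item for $s=4$ and $p=m=3$, let $C=S^3\cup_{\alpha_1}e^7$, where
    $\alpha_1\in\pi_6(S^3)$ has order $3$.
  \end{enumerate}
  The cells of $C$ outside $S^m$ have dimension at least $m+3$, so the
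  inclusion of $S^m$ extends to a map $f:C\to Z$.  The top class
  $[C]\in H_{m+s}(C;\F_p)$ has nonzero image under $f$.  In case (1),
  this is because the top cell maps to the generator of
  $$H_{m+3}(Z)\cong\pi_{m+3}(Z,S^m)\cong\pi_{m+2}(S^m)\cong\Z/2.$$
  In cases (2) and (3), the bottom cohomology class of $C$ comes from
  $Z$, and the top class is obtained from it by applying
  $\mathrm{Sq}^{4i}$ or $\mathcal{P}^1$, respectively
  \cite[\S4.L]{Hat}.

  Let $C'$ be $C$ without its top cell, and consider the cofiber
  sequence
  $$C'\wedge Z\to C\wedge Z\to S^{m+s}\wedge Z.$$
  We claim that the bottom cell of $S^{m+s}\wedge Z$ lifts to a class
  $z\in\pist_{2m+s}(C\wedge Z)$.  The obstruction lies in
  $\pist_{2m+s-1}(C'\wedge Z)$.  By the Freudenthal theorem,
  $\pist_{m+j}(Z)$ is a quotient of $\pi_{m+j}(Z)=0$ for
  $2\le j\le m-1$.  In cases (1) and (2), a cell of $C'$ of dimension
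  $m+t$ contributes the group $\pist_{m+s-1-t}(Z)$, and
  $2\le s-1-t\le m-1$, so the obstruction group is zero.  In case (3),
  the obstruction is $\pm\alpha_1$ on the bottom cell of
  $S^3\wedge Z$, and it vanishes because $\pi_6(Z)=0$.

  The Hurewicz image of $(f\wedge\id)_*z$ has the nonzero K\"unneth
  component $f_*[C]\otimes[S^m]$, so $s$ is $p$-good.
\end{proof}

\begin{proof}[Proof of Thm.\ \ref{thm:nonzero}]
  First let $k=qm+1+s$ with $q\ge1$ and $s\in\{0,1\}$.  If $q=1$, then
  $k$ is $n$ or $n+1$.  These known cases also follow from
  Theorem~\ref{thm:heis}, since $\pi_k(S^n)\ne0$ then injects into
  $\pi_k(P)$.  If $q\ge2$, we apply Lemma~\ref{lem:detect}.  The bottom
  cell $b:S^{qm+1}\to\Sigma(\Omega P)^{\wedge q}$ factors through
  $\Sigma Z^{\wedge q}$ and is nonzero in homology, which settles the
  case $s=0$.  Since $P$ has no cells of dimension $n+1$ or $n+2$, the
  operations $\mathrm{Sq}^1$ and $\mathrm{Sq}^2$ vanish on
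  $H^n(P;\F_2)$, and hence on $H^m(\Omega P;\F_2)$.  By the Cartan
  formula, $\mathrm{Sq}^2$ vanishes on the bottom class of
  $\Sigma(\Omega P)^{\wedge q}$.  It does not vanish on the bottom
  class of the mapping cone of $\eta$, so $b\circ\eta\ne0$.  This
  settles the case $s=1$, and with it the whole theorem for $n\le3$.

  Now let $n\ge4$, so that $\zeta$ is a homotopy equivalence.  Suppose
  that $k=qm+1+s$, where $s\le qm$ is a sum of $r\ge1$ numbers that are
  $p$-good for the same $p$, and $q\ge2r$.  Take the smash product of
  the corresponding $r$ stable classes and $q-2r$ copies of the bottom
  cell of $Z$.  By the K\"unneth formula, this is a nonzero class in
  $\pist_{qm+s}(Z^{\wedge q})$.  Since $\Sigma Z^{\wedge q}$ is
  $qm$-connected and $k\le2qm+1$, the class comes from
  $\pi_k(\Sigma Z^{\wedge q})$.  Thus $\pilip_k(\H^n)\ne0$ by
  Lemma~\ref{lem:detect}.

  It remains to write the degrees in the theorem in this form.  For
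  $k=2n+2$, take $q=2$ and $s=3$.  Let $k\ge8n$.  If $m=3$, only the
  multiples of $3$ are left, and for these we take $p=3$, $s=4+4$, and
  $q=(k-9)/3$.  If $m\ge4$, write $k=qm+1+s$ with $6\le s\le m+5$;
  then $q\ge8$.  We have $s=3j+4i$ with $0\le j\le3$ and $i\ge0$.  If
  $j\ge2$, then $4i\le m$.  If $j\le1$, then
  $4i\le m+5\le12\lfloor m/4\rfloor$, so $4i$ is a sum of at most three
  multiples of $4$, each at most $m$.  Either way, $s$ is a sum of at
  most four $2$-good numbers, and the proof is complete.
\end{proof}

\end{document}
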